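\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\one{\mathbf{1}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
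\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Tunnelling through KAM tori and widths of resonances]{Tunnelling through KAM tori and widths of highly excited shape resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider semiclassical Schr\"odinger operators in dimension two with an analytic potential. We prove that tunnelling through a positive measure family of KAM tori is $O(e^{-c/h})$, with no assumption of integrability or symmetry. For most values of $h$, we deduce KAM quasimodes with error $O(e^{-c/h})$, and resonances of that width in the absence of any potential barrier. We also deduce that, for an open set of analytic wells and most $h$, most of the highly excited shape resonances are exponentially narrower than the Agmon distance predicts.
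\end{abstract}

\maketitle

{\it Keywords:} Resonances; dynamical tunnelling; KAM tori; semiclassical.

{\it Subject classifications:} 35B34; 35P20; 37J40; 81Q20.

\section{Introduction}

A potential well surrounded by a barrier produces resonances of $P=-h^2\Delta+V(x)$ that are exponentially close to the real axis \cite{CDKS, HeSj}. Let $S_0$ be the Agmon distance, at energy $E_0$, between the well and the unbounded part of the classically allowed region. The resonances $\rho(h)$ that tend to $E_0$ satisfy $\limsup h\ln|\Im\rho|\le -2S_0$, and a basic question is whether they obey the Agmon law
\be\label{agmonlaw}
\lim_{h\to0_+}h\ln|\Im\rho|=-2S_0 .
\ee
This is known for the ground state \cite{HeSj, FLM} and in dimension one \cite{Se}. For highly excited states of an analytic well in several dimensions, Dalla Venezia and Martinez \cite{DaMa} proved (\ref{agmonlaw}) under a condition [ND]: the state must not be exponentially small at the points where the minimal geodesics leave the well. They note that [ND] is necessary, and that it follows from a strong covering property of the classical flow. This leaves open what happens in a typical analytic well.

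In such a well, the energy shells close to the bottom are almost filled by KAM tori, and the covering property fails. One must then decide whether a state carried by a torus is $O(e^{-c/h})$ on other parts of its own energy shell. This is the problem of dynamical tunnelling \cite{DaHe, GRR}. In an integrable system, an analytic first integral can serve as an exponential weight. In a non-integrable one, the constructions of Colin de Verdi\`ere and Lazutkin \cite{CdV, La} have errors $O(h^\infty)$. For analytic potentials, the best result we know is that of Popov \cite{Po1, Po2}, with errors $O(e^{-c/h^{\varkappa}})$ for some $\varkappa<1$. The loss comes from the optimal truncation of a divergent normal form, and such a bound is invisible on the scale of (\ref{agmonlaw}). The physical picture is also delicate: the complexified tori end at natural boundaries, and classical resonances enhance the tunnelling far above its integrable value \cite{BSU, Sh}.

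Here we show that, in dimension two, the bound $O(e^{-c/h})$ nevertheless holds. We obtain three results.
\begin{itemize}
\item For all small $h$, the resolvent is $O(e^{-c/h})$ between the two sides of a family of KAM tori, as long as the distance to the spectrum is at least a power of $h$ (Theorem \ref{barrier}).
\item For most $h$, all but an arbitrarily small proportion of the KAM quasimodes can be improved to quasimodes with error $O(e^{-c/h})$ (Theorem \ref{quasi}). They give resonances of width $O(e^{-c/h})$ without any potential barrier. By Burq's lower bound \cite{Bu}, the power of $h$ is optimal.
\item At fixed energies close to the bottom of a generic analytic well with finitely many minimal geodesics, the law (\ref{agmonlaw}) fails for most resonances and most $h$ (Theorem \ref{shape}). The failure persists under analytic perturbations of $V$.
\end{itemize}
We do not compute the best constant $c$. The restriction to dimension two is essential to the method, since the tori must separate the energy shell.

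From a technical point of view, we never push a normal form to high accuracy. A family of positive measure contains about $1/h$ tori at mutual distances of order $h$. We gain a fixed factor across each of them, and we lose nothing in the gaps, whatever the dynamics is there. To do so, we attach to each torus a globally analytic observable $Q$ that almost commutes with $P$ near this torus only. The mass lying beyond the torus is measured with the Fermi function $(1+e^{-2\beta Q/h})^{-1}$. The derivative and the commutators of this function of $Q$ involve only conjugations by $e^{yQ/h}$ with $|y|\le\beta$, which analyticity controls.

Exponential conjugation goes back to Combes and Thomas \cite{CoTh} (see \cite{Ma1} for microlocal weights), and the accumulation of local gains is in the spirit of multiscale analysis \cite{FrSp}. Our symbol norms are those of \cite{BGP}. The separation of quasi-eigenvalues in Section \ref{secquasi} follows Gomes and Hassell \cite{GoHa}, with $h$ itself as the parameter.

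\section{Notations and assumptions}

We work with $P=-h^2\Delta+V$ on $L^2(\R^2)$, and we write $X=(x,\xi)$ and $p(X)=\xi^2+V(x)$. The Weyl quantization is denoted by $\Op$, the associated product of symbols by $\#$, and the usual symbol classes by $S(1)$ and $S(\langle\xi\rangle^{k})$; see \cite{Ma1}. For $\alpha\in\R^4$ we set
$$
\phi_\alpha(x)=(\pi h)^{-1/2}e^{i(x-\alpha_x)\cdot\alpha_\xi/h-|x-\alpha_x|^2/2h},\qquad Tu(\alpha)=(2\pi h)^{-1}\langle u,\phi_\alpha\rangle .
$$
The FBI transform $T$ is an isometry from $L^2(\R^2)$ into $L^2(\R^4)$.

\medskip
{\bf Assumption 1.} {\it $V$ is real, and extends to a bounded holomorphic function on a strip $\{|\Im x|<\sigma_0\}$.}

\begin{definition}
A {\it KAM chart} consists of a $C^\infty$ exact symplectic embedding $\kappa:\T^2\times D\to\R^4$, with $D\subset\R^2$ open, a function $K\in C^\infty(D)$, and a compact set $\cR\subset\R$ of positive measure, with the following properties. Here $(\theta,I)$ are the variables of $\T^2\times D$, and $\omega=\nabla K$.
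\begin{itemize}
\item[(K1)] $\omega_2\ne0$, and with $s=\omega_1/\omega_2$ the map $(K,s)$ is a diffeomorphism from $D$ onto an open rectangle whose second side contains $\cR$.
\item[(K2)] There are $\gamma,\tau>0$ such that $|sk_1+k_2|\ge\gamma|k|^{-\tau}$ for $s\in\cR$ and $k\in\Z^2\setminus0$. The function $p\circ\kappa-K$ vanishes to infinite order on $\T^2\times\{s\in\cR\}$.
\item[(K3)] The map $I\mapsto\kappa(\cdot,I)$ is $C^\infty$, with values in the bounded holomorphic maps on a fixed strip $\{|\Im\theta|<r\}$.
\end{itemize}
We write $\cT(E,s)$ for the image of the torus on which $(K,s)$ takes the value $(E,s)$. For $s\in\cR$ it is an invariant Lagrangian torus in $p^{-1}(E)$, called a KAM torus.
\end{definition}

Such charts are the output of the KAM theorem, in the form proved in \cite{Pos, Po1} (see also \cite{Po3}). Let $H^0(I)$ be analytic with invertible Hessian, and fix a Diophantine constant. For every sufficiently small analytic perturbation $H$ of $H^0$, there is an exact symplectic map, analytic in $\theta$ and smooth in $I$, that reduces $H$ to a function $K(I)$ modulo terms that are flat on the Diophantine tori (up to a null set of frequencies). The map tends to the identity, and $K-H^0$ tends to $0$, in every $C^k$ norm as the perturbation tends to $0$. The smallness condition does not involve the linear part of $H^0$. Property (K1) is the isoenergetic non-degeneracy condition.

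\begin{definition}
A {\it KAM domain} at energy $E_0$ is a compact set $\Omega\subset p^{-1}(E_0)$ that is the closure of its interior $\Omega^\circ$, and whose boundary is a finite disjoint union of KAM tori $\cT(E_0,s_i)$. Each $s_i$ is required to be a Lebesgue density point of the set $\cR$ of the corresponding chart. Interior and boundary are relative to $p^{-1}(E_0)$.
\end{definition}

Nothing is assumed on the flow inside or outside $\Omega$. For the construction of quasimodes we also use the condition
$$
\partial_s(I\cdot\omega)\ne0\ \mbox{ on }D,\eqno{\rm (T)}
$$
where the derivative is taken at fixed $K$. On a KAM torus, $I\cdot\omega$ is twice the mean kinetic energy.

We need the quantum Birkhoff normal form only modulo $O(h^\infty)$ (\cite{CdV, Po2}; see also \cite[Section 2]{GoHa}). It is obtained by quantizing $\kappa$ and solving one homological equation at each order in $h$. Over any relatively compact part of $D$, there is a microlocally unitary Fourier integral operator $\mathbf U$ associated with $\kappa$ such that $\mathbf U^*P\mathbf U$ has symbol $K(I;h)+R(\theta,I;h)$. Here $K(I;h)=K(I)+O(h)$ is real and smooth in $(I,h)$, and all the terms of the expansion of $R$ are flat on $\{s\in\cR\}$. The operator $\mathbf U$ acts on the span of the functions $e_k=(2\pi)^{-1}e^{i(k+\vartheta)\cdot\theta}$, $k\in\Z^2$, where $4\vartheta$ is the Maslov class. We use two consequences.
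\begin{itemize}
\item[(Q1)] The pair of operators $\widehat I=\mathbf U\,hD_\theta\,\mathbf U^*$ has a real Weyl symbol $\sim\sum_j h^jI^{(j)}$, with $I^{(0)}=I\circ\kappa^{-1}$. All the terms of the symbol of $[P,\widehat I\,]$ are flat on the KAM tori.
\item[(Q2)] Let $I_k=h(k+\vartheta)$, $\mu_k(h)=K(I_k;h)$ and $w_k=\mathbf Ue_k$. For $I_k$ within distance $2h$ of $\{s\in\cR\}$, the $w_k$ are orthonormal modulo $O(h^\infty)$, and $(P-\mu_k)w_k=O(h^\infty)$. Moreover, $Tw_k$ is $O(h^\infty)$ in $L^2$ at any fixed distance from $\kappa(\T^2\times\{I_k\})$. These estimates are uniform in $k$.
\end{itemize}

\section{Resonances}

{\bf Assumption 2.} {\it $V$ is holomorphic and bounded in $\{|\Im x|<\sigma_0\langle\Re x\rangle\}$, and has a limit $V_\infty$ at infinity in this set.}
\medskip

The resonances near $(V_\infty,+\infty)$ are then defined by analytic distortion \cite{Hu}. We recall the passage from quasimodes to resonances \cite{TaZw, St}.
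\begin{itemize}
\item[(R0)] Suppose $\|u\|=1$ and $\|(P-E)u\|\le e^{-c/h}$, with $u$ supported in a fixed compact set and $E$ in a fixed compact subset of $(V_\infty,+\infty)$. Then, for any $c'<c$, any $N$, and $h$ small enough, there is a resonance with $|\Re\rho-E|\le h^N$ and $|\Im\rho|\le e^{-c'/h}$.
\end{itemize}
Shape resonances appear in the following situation, which is that of \cite{DaMa}.

\medskip
{\bf Assumption 3.} {\it $E_0>V_\infty$, and $\{V\le E_0\}$ is the disjoint union of a compact connected set $U$ and a closed set $\cM$. The energy $E_0$ is non-trapping above $\cM$.}
\medskip

Let $\ddot O=\R^2\setminus\cM$, let $d_V$ be the pseudo-distance associated with $(V-E_0)_+dx^2$, and let $S_0=d_V(U,\cM)$. We set
$$
Z=\{x\in\ddot O\setminus U\,;\ d_V(U,x)+d_V(x,\cM)=S_0\},\qquad\Gamma=\overline Z\cap U .
$$
Thus $\Gamma\subset\partial U$ is the set of points where minimal geodesics leave the well. It is finite under the hypotheses of \cite{DaMa}.

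Let $\widetilde P=-h^2\Delta+\widetilde V$, where $\widetilde V$ is smooth, equal to $V$ near $U$, greater than $E_0$ outside $U$, and constant near infinity. Let ${\rm Res}_\delta$ be the set of resonances with $|\Re\rho-E_0|\le\delta$ and $|\Im\rho|\le h$, counted with multiplicity. The following facts hold for $\delta$ small; see \cite[Section 9]{HeSj} and \cite{Ma2, NSZ}.
\begin{itemize}
\item[(R1)] There is $c>0$ such that each $\rho\in{\rm Res}_\delta$ lies within $e^{-c/h}$ of $\sigma(\widetilde P)$. An interval in $[E_0-\delta,E_0+\delta]$ whose ends are at distance at least $h^N$ from $\sigma(\widetilde P)$ contains as many of the numbers $\Re\rho$ as eigenvalues of $\widetilde P$.
\item[(R2)] Given $\eps>0$, if $\delta$ is small enough, the resonant states with $\|u\|_{L^2(\ddot O)}=1$ satisfy $\|e^{\min(d_V(U,\cdot),S_0)/h}u\|_{H^1(\ddot O)}=O(e^{\eps/h})$.
\item[(R3)] Let $V_1\in C_0^\infty(\ddot O)$ be non-negative, with $V+V_1>E_0$ on $U$. If $\delta$ is small enough, the outgoing resolvent $R_1(z)$ of $P+V_1$ is holomorphic for $|\Re z-E_0|\le\delta$, $|\Im z|\le h$. It is $O(h^{-C})$ there from $L^2_{\rm comp}$ to $H^1_{\rm loc}$.
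\end{itemize}

Finally, we introduce a condition on the $4$-jet of $V$ that is open and dense.

\medskip
{\bf Assumption 4.} {\it $V$ has a non-degenerate local minimum $V(0)=0$. Its frequencies $\lambda=(\lambda_1,\lambda_2)$ satisfy $k\cdot\lambda\neq0$ for $0<|k_1|+|k_2|\le4$. The Birkhoff normal form $\lambda\cdot I+\frac12AI\cdot I$ of $p$ satisfies $\det A\ne0$ and $A\lambda^\perp\cdot\lambda^\perp\ne0$.}

\section{Main Results}

\begin{theorem}\label{barrier}
Suppose Assumption 1, and let $\Omega$ be a KAM domain at energy $E_0$. Let $\cC_+\subset\R^4$ be compact and $\cC_-\subset\R^4$ be closed, with
$$
\cC_+\cap\cC_-=\emptyset,\qquad\cC_+\cap p^{-1}(E_0)\subset\Omega^\circ,\qquad\cC_-\cap\Omega=\emptyset .
$$
For every integer $N\ge1$ there are $c,\delta>0$ such that, for all $h$ small enough,
\be\label{mainest}
\|\one_{\cC_+}T(P-z)^{-1}T^*\one_{\cC_-}\|\le e^{-c/h}
\ee
whenever $|\Re z-E_0|\le\delta$, $|\Im z|\le h$ and $\dist(z,\sigma(P))\ge h^N$.
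\end{theorem}

\begin{remark}
Taking adjoints exchanges $\cC_+$ and $\cC_-$. By Cauchy's formula, (\ref{mainest}) also holds, with a smaller $c$, for $e^{-itP/h}e^{-(P-E_0)^2/h}$ with $|t|\le h^{1-N}$. Likewise, let $u$ be a normalized eigenfunction whose eigenvalue is simple, close to $E_0$, and at distance at least $2h^N$ from the rest of the spectrum. Then $\|Tu\|_{L^2(\cC_+)}\|Tu\|_{L^2(\cC_-)}\le e^{-c/h}$.
\end{remark}

Given $M\ge1$, we call a set $\cH\subset(0,1]$ {\it $M$-exceptional} if $|\cH\cap(0,h]|=O(h^M)$. For $M\ge3$, the corresponding values of $1/h$ form a set of finite measure.

\begin{theorem}\label{quasi}
Suppose Assumption 1, and consider a KAM chart satisfying {\rm(T)}. Let $[E_1,E_2]$ be an interval in the range of $K$, let $\Lambda$ be the union of the tori $\cT(E,s)$ with $E\in[E_1,E_2]$ and $s\in\cR$, and let $\cV$ be a neighborhood of $\Lambda$. For any $\eta>0$ and $M\ge1$, there are $c>0$ and an $M$-exceptional set $\cH$ with the following property. For small $h\notin\cH$, there is a family of normalized functions $u_k$ and real numbers $E_k$ such that
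\be\label{expquasi}
\|(P-E_k)u_k\|+\|Tu_k\|_{L^2(\R^4\setminus\cV)}\le e^{-c/h},
\ee
and $\langle u_k,u_l\rangle=O(h^\infty)$, $|E_k-E_l|\ge h^{M+6}$ for $k\ne l$. For every fixed interval $\Delta\subset[E_1,E_2]$,
\be\label{count}
\liminf_{h\to0,\ h\notin\cH}(2\pi h)^2\,\#\{k\,;\,E_k\in\Delta\}\ge(1-\eta)\vol(\Lambda\cap p^{-1}(\Delta)).
\ee
\end{theorem}

\begin{corollary}\label{cor}
In the situation of Theorem \ref{quasi}, there are $c>0$ and an $M$-exceptional set $\cH$ such that the following holds for small $h\notin\cH$.
\begin{itemize}
\item[(i)] Under Assumption 2, and if $E_1>V_\infty$, there are at least $(1-\eta)(2\pi h)^{-2}\vol\Lambda$ distinct resonances with $\Re\rho\in[E_1,E_2]$ and $|\Im\rho|\le e^{-c/h}$.
\item[(ii)] Suppose that the spectrum of $P$ is discrete near $[E_1,E_2]$, and that $\Lambda$ is disjoint from its image under $\xi\mapsto-\xi$. Then $[E_1,E_2]$ contains at least $(1-\eta)(2\pi h)^{-2}\vol\Lambda$ disjoint pairs of eigenvalues with splitting at most $e^{-c/h}$.
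\end{itemize}
\end{corollary}

In the next statement, $|\cdot|$ denotes arc length on $\partial U$.

\begin{theorem}\label{shape}
Suppose Assumptions 2 and 4. For every $\eta>0$ there is $\eps_0>0$, locally uniform in $V$, with the following property. Let $E_0\in(0,\eps_0)$ satisfy Assumption 3, with $0\in U$, and suppose that $|\Gamma|\le\eps_0|\partial U|$ (for instance, that $\Gamma$ is finite). Then, for every $M\ge1$, there are $c>0$ and an $M$-exceptional set $\cH$ such that, for every small enough $\delta>0$ and all small enough $h\notin\cH$, a proportion at least $1-\eta$ of the resonances in ${\rm Res}_\delta$ satisfy
\be\label{narrow}
|\Im\rho|\le e^{-2(S_0+c)/h}.
\ee
\end{theorem}

Since $c$ does not depend on $\delta$, the gain in (\ref{narrow}) is not due to the variation of the Agmon distance with the energy.

\begin{remark}
Theorem \ref{shape} applies to $V(x)=(x_1^2+2x_2^2)e^{-|x|^2}$ for all small $E_0>0$. Indeed, $\lambda=(2,2\sqrt2)$, and averaging the quartic terms gives
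$$
\tfrac12AI\cdot I=-\tfrac32\big(I_1^2+\sqrt2\,I_1I_2+I_2^2\big),
$$
which satisfies Assumption 4. Assumption 3 follows from $x\cdot\nabla V=2(1-|x|^2)V$, with $x\cdot\xi$ as an escape function. Finally, $V(x)\ge V(|x|,0)$, with equality only for $x_2=0$. Hence $Z$ lies on the $x_1$-axis, and $\Gamma$ consists of two points.
\end{remark}

\begin{remark}
Minimal geodesics leave $\partial U$ along trajectories of $\xi^2-V$ that start at rest. Therefore $\Gamma$ depends upper semicontinuously on $V$. Since Assumptions 3 and 4 are open, the conclusion of Theorem \ref{shape} holds for all potentials close to the previous example, in the sup norm on the complex set of Assumption 2.
\end{remark}

\section{Reduction to an ordering of symbols}

For $\sigma>0$, let $|a|_\sigma$ be the supremum of $|a|$ on the tube $\{X\in\C^4\,;\,|\Im X|<\sigma\}$. Let $\cA_\sigma$ be the space of real functions
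$$
q(X)=q_\infty+\int e^{iX\cdot\Xi}\,\widehat q(\Xi)\,d\Xi,\qquad\|q\|_\sigma:=|q_\infty|+\int e^{\sigma|\Xi|}|\widehat q(\Xi)|\,d\Xi<\infty,
$$
where $q_\infty$ is a constant. This norm is invariant under translations, and it bounds $|q|_\sigma$. We write $Q=\Op(q)$, and we denote by $\cL_qa$ the Weyl symbol of $\frac ih[Q,\Op(a)]$.

\begin{lemma}\label{conj}
Let $q$ stay in a bounded subset of $\cA_\sigma$. There are $C,y_0>0$ such that, for $a$ holomorphic in the tube of width $\sigma/2$, one has $|\cL_q^ka|_{\sigma/4}\le(Ck)^k|a|_{\sigma/2}$ for $k\geq1$, and
$$
e^{-yQ/h}\Op(a)e^{yQ/h}=\Op\Big(\sum_{k\ge0}\frac{(iy)^k}{k!}\cL_q^ka\Big),\qquad|y|\le y_0 .
$$
If $q$ and $a$ depend smoothly on $h\in[0,1]$, the series can be differentiated term by term in $h$ any number of times.
\end{lemma}

\begin{proof}
For $\Xi=(\Xi_1,\Xi_2)\in\R^2\times\R^2$, put $\Xi^\sharp=(\Xi_2,-\Xi_1)$. Since $e^{iX\cdot\Xi}\#a=e^{iX\cdot\Xi}a(X+h\Xi^\sharp/2)$, we have
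\be\label{moyal}
\cL_qa(X)=i\int\widehat q(\Xi)e^{iX\cdot\Xi}\int_{-1/2}^{1/2}(\Xi^\sharp\cdot\nabla a)(X+th\Xi^\sharp)\,dt\,d\Xi .
\ee
The translations are real. Cauchy's inequalities thus give $|\cL_qa|_{\sigma'}\le C(\sigma''-\sigma')^{-1}|a|_{\sigma''}$ for $\sigma'<\sigma''\le\sigma/2$. Dividing $[\sigma/4,\sigma/2]$ into $k$ equal parts gives the bound on $\cL_q^ka$. The two sides of the identity have the same Taylor coefficients in $y$, and the left one is entire. Finally, each $h$-derivative of (\ref{moyal}) costs at most one more derivative of $a$. Hence $j$ derivatives in $h$ multiply the bound on $\cL_q^ka$ by at most $C_jk^{2j}$.
\end{proof}

For a small constant $\beta>0$, we use the functions
$$
F(t)=\frac1{1+e^{-2\beta t/h}},\qquad G(t)=\frac1{2\cosh(\beta t/h)} .
$$
They satisfy $G^2=F(1-F)$, and a direct computation gives
\be\label{shift}
F(t-h)\le F(t)-(1-e^{-2\beta})\,G(t)^2 .
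\ee
The function $F$ is not operator monotone, but it preserves the order of analytic symbols in the following sense.

\begin{lemma}\label{mono}
Let $q,q'$ stay in a bounded subset of $\cA_\sigma$, and suppose that $q'-q\ge c_0\|q'-q\|_\sigma$ on $\R^4$, with $c_0>0$ fixed. If $\beta$ and $h$ are small enough, depending only on the bounded set and on $c_0$, then $F(\Op(q))\le F(\Op(q'))$.
\end{lemma}

\begin{proof}
Let $Q_t=\Op(q+t(q'-q))$, $\dot Q=\Op(q'-q)$ and $Y=e^{\beta Q_t/h}$. Then $F(Q_t)=1-(1+Y^2)^{-1}$ and $G(Q_t)=Y(1+Y^2)^{-1}$. Duhamel's formula for the derivative of $Y^2$ gives
$$
\frac d{dt}F(Q_t)=\frac1h\,G(Q_t)\Big(\int_{-\beta}^{\beta}e^{yQ_t/h}\dot Qe^{-yQ_t/h}dy\Big)G(Q_t).
$$
The integral is self-adjoint. By Lemma \ref{conj} it equals $2\beta(\dot Q+O(\beta\|q'-q\|_\sigma))$. By the sharp G\aa rding inequality, $\dot Q\ge(c_0-Ch)\|q'-q\|_\sigma$. So the derivative is non-negative.
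\end{proof}

\section{Construction of the weights}\label{secweights}

We are now in the situation of Theorem \ref{barrier}. For each component $\cT(E_0,s_i)$ of $\partial\Omega$, choose $\epsilon_i=\pm1$ so that $\Omega$ lies on the side $\epsilon_i(s-s_i)\ge0$. For $(E,t)$ close to $(E_0,0)$, set
$$
\cT_{E,t}=\bigcup_i\cT(E,s_i+\epsilon_it),\qquad d=\min(1,\dist(\cdot,\cT_{E,t})).
$$
Let $\cR_*$ be the set of $t\ge0$ such that each $s_i+\epsilon_it$ belongs to the set $\cR$ of its chart. Since the $s_i$ are density points,
\be\label{density}
|\cR_*\cap[0,t]|>0\quad\mbox{for all }t>0 .
\ee

Let $\cF_n$ be the class of symbols $r\sim\sum_jh^jr_j$ in $S(1)$ such that $r_j$ vanishes to order $n-2j$ on $\cT_{E,t}$; there is no condition when $n\le2j$. Let $\cG$ be the algebra of functions $q$ that are holomorphic in a tube, real on $\R^4$, and such that $q-q_\infty=O(e^{-|\Re X|})$ for some constant $q_\infty$. Bounded subsets of $\cG$ are understood with a common tube. They are bounded in $\cA_\sigma$ for $\sigma$ small. For $q\in\cG$, the symbol $\cL_qp=-2\xi\cdot\partial_xq+\cL_qV$ is bounded and holomorphic in a tube.

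\begin{proposition}\label{weights}
For every $n\ge1$ there are $\delta,t_*,\eps,\sigma,C>0$ and, for $|E-E_0|\le\delta$ and $t\in\cR_*\cap[0,t_*]$, symbols $q^{E,t}=\sum_{j=0}^nh^jq_j^{E,t}$, with coefficients bounded in $\cG$ and in $\cA_\sigma$, such that:
\begin{itemize}
\item[(a)] $q_0\ge3\eps$ on $\cC_+$, and $q_0\le-3\eps$ on $\cC_-$.
\item[(b)] For $t<t'$, $q_0^{E,t}-q_0^{E,t'}\ge(t'-t)/4$ on $\R^4$, and $\|q_0^{E,t}-q_0^{E,t'}\|_\sigma\le C(t'-t)$.
\item[(c)] In a fixed neighborhood of $\partial\Omega$, $(\theta,p-E,q_0)$ are uniformly smooth coordinates, and $\cT_{E,t}=\{p=E,\ q_0=0\}$. Outside any fixed neighborhood of $\cT_{E,t}$, the function $|p-E|+|q_0|$ is uniformly bounded from below.
\item[(d)] $\cL_qp\in\cF_n$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: analyticity of the quantum actions along the tori.} We work in one chart. Say that a smooth function $f$ has {\it analytic jets} if, for each multi-index $\nu$, the function $\partial_I^\nu(f\circ\kappa)(\cdot,I)$ extends to a bounded holomorphic function on a strip, locally uniformly for $s(I)\in\cR$. By (K3), these functions form an algebra that contains $p$ and $I^{(0)}$. This algebra is stable under $\partial_X$, because the entries of $(d\kappa)^{-1}$ are, up to sign, entries of the symplectic matrix $d\kappa$.

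We claim that every $I^{(j)}$ in (Q1) has analytic jets. Modulo flat functions, (Q1) expresses $H_pI^{(j)}$ as a sum of products of derivatives of $p$ and of the $I^{(i)}$ with $i<j$. Moreover, $H_p=\omega(I)\cdot\partial_\theta$ modulo a flat vector field. We apply $\partial_I^\nu$ and argue by induction on $j$ and $|\nu|$. On a KAM torus, we find that $\omega\cdot\partial_\theta\,\partial_I^\nu(I^{(j)}\circ\kappa)$ is uniformly analytic. By (K2), the non-zero Fourier coefficients of $\partial_I^\nu(I^{(j)}\circ\kappa)$ decay exponentially. Its mean is bounded because $I^{(j)}$ is smooth. This proves the claim.

\smallskip
{\it Step 2: local analytic symbols.} Near the $i$-th component of $\partial\Omega$, let $I_{E,t}$ be the action of $\cT(E,s_i+\epsilon_it)$, and let $\ell=\epsilon_i\nabla s(I_{E_0,0})$. Let $\kappa_{E,t}(\theta,J)$ be the Taylor polynomial of degree $n$ in $J$ of $\kappa(\theta,I_{E,t}+J)$. By (K3), its inverse gives holomorphic coordinates $(\theta,J)$ in a fixed complex neighborhood of the torus, and they depend smoothly on $(E,t)$. We set
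$$
g_0=\ell\cdot J,\qquad\varphi=J_1^2+J_2^2 .
$$
For $1\le j\le n$ and $t\in\cR_*$, let $g_j(\theta,J)$ be the Taylor polynomial of degree $n$ in $J$ of $\ell\cdot I^{(j)}\circ\kappa(\theta,I_{E,t}+J)$. By Step 1, the $g_j$ are holomorphic and uniformly bounded in a fixed complex neighborhood of $\partial\Omega$. For $0\le j\le n$,
\be\label{jets}
g_j\mbox{ is the coefficient of }h^j\mbox{ in the symbol of }\ell\cdot(\widehat I-I_{E,t}),\mbox{ up to }O(d^{n+1}).
\ee
At $(E,t)=(E_0,0)$, the restriction of $g_0$ to $p^{-1}(E_0)$ vanishes simply on $\partial\Omega$ and is positive on the side of $\Omega$. Also $\partial_tg_0=-1$ on $\partial\Omega$.

\smallskip
{\it Step 3: global extension of jets.} Let $\chi=\chi(\Re X)$ be a cutoff with values in $[0,1]$, equal to $1$ near $\partial\Omega$ and supported close to it. On the real domain, $\varphi$ is comparable to $d^2$. Hence, in a thin tube and for $(E,t)$ close to $(E_0,0)$, $|\varphi|$ is bounded from below on $\supp\chi\cap\supp(1-\chi)$.

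Let $f$ be bounded and holomorphic near $\supp\chi$ in this tube, and real on the real domain. The form $e^{X\cdot X}f\varphi^{-n}\bar\partial\chi$ is bounded and $\bar\partial$-closed, and has bounded support. The tube is convex. By H\"ormander's theorem \cite[Theorem 4.4.2]{Ho}, this form is the $\bar\partial$ of a function in $L^2((1+|X|^2)^{-2})$. We take the solution of minimal norm, which is a bounded linear function of the form, and we multiply it by $e^{-X\cdot X}$. Symmetrizing under complex conjugation and using interior estimates, we obtain, in a smaller tube, a function $w[f]$ that is real on $\R^4$ and satisfies
$$
\bar\partial w[f]=f\varphi^{-n}\bar\partial\chi,\qquad|w[f]|\le Ce^{-|\Re X|}\sup|f| .
$$
The function $m[f]=\chi f\varphi^{-n}-w[f]$ is meromorphic. Fix $C_0\ge1+\sup|w[1]|$, and set
$$
b=\frac1{C_0+m[1]},\qquad\cE f=b\,m[f] .
$$
Where $\chi=1$, these functions are
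$$
b=\frac{\varphi^n}{1+\varphi^n(C_0-w[1])},\qquad\cE f=\frac{f-\varphi^nw[f]}{1+\varphi^n(C_0-w[1])} .
$$
In both expressions the denominators are at least $1$ on the real domain, so they remain bounded from below in a thinner tube. Therefore $b$ and $\cE f$ belong to $\cG$, with limits $1/C_0$ and $0$ at infinity. On $\R^4$,
\be\label{ext}
C^{-1}d^{2n}\le b\le Cd^{2n},\qquad\cE f=f+O(d^{2n})\ \mbox{ near }\cT_{E,t}.
\ee
The solution operator for $\bar\partial$ is linear and does not depend on $(E,t)$. Hence $b$ and $\cE g_0$ are $C^1$ functions of $(E,t)$ with values in $\cG$.

\smallskip
{\it Step 4: signs.} We first take $(E,t)=(E_0,0)$. The sets
$$
\cC'_+=\Omega^\circ\cup\cC_+,\qquad\cC'_-=(p^{-1}(E_0)\setminus\Omega)\cup\cC_-
$$
are disjoint and closed in $\R^4\setminus\partial\Omega$, and the first one is bounded. So there is a continuous function $q^\sharp$, equal to $\cE g_0$ near $\partial\Omega$ and to $-1$ near infinity, such that $\pm q^\sharp\ge c\,d$ on $\cC'_\pm$. The function $k^\sharp=(q^\sharp-\cE g_0)/b$ is continuous and has a limit at infinity. By truncation and convolution with a Gaussian, it is a uniform limit of elements of $\cG$. We fix $k\in\cG$ so close to $k^\sharp$ that $\cE g_0+kb=q^\sharp+(k-k^\sharp)b$ satisfies $\pm(\cE g_0+kb)\ge c\,d/2$ on $\cC'_\pm$ and has a negative limit at infinity.

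For general $(E,t)$, we keep the same $k$ and define
$$
q_0=\cE g_0+(k-C_1t)\,b,\qquad q_j=\cE g_j\quad(1\le j\le n).
$$
At $(E_0,0)$, the bounded function $\partial_t(\cE g_0+kb)$ equals $-1$ on $\partial\Omega$, by (\ref{ext}). Since $b$ is bounded from below away from $\partial\Omega$, we can choose $C_1$ so that $\partial_tq_0\le-1/2$ on $\R^4$ at $(E_0,0)$. By continuity, $\partial_tq_0\le-1/4$ for $(E,t)$ close to $(E_0,0)$. This gives (b).

Properties (a) and (c) hold at $(E_0,0)$, because $dp$ and $dg_0$ are independent conormals to $\partial\Omega$. They persist for nearby parameters with $t\in\cR_*$, since then $p-E$ and $q_0$ both vanish on $\cT_{E,t}$.

Finally, by (\ref{jets}) and (\ref{ext}), the first $n+1$ coefficients of $q$ agree with those of the symbol of $\ell\cdot(\widehat I-I_{E,t})$ up to $O(d^{n+1})$. The coefficient of $h^j$ in $\cL_qp$ involves at most $j+1$ derivatives of $q_0,\dots,q_j$. By (Q1), it vanishes to order $n-j$. This proves (d).
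\end{proof}

\section{Propagation across the tori}

We set $m=N+1$ and $n=m(m+2)$, and we take the symbols of Proposition \ref{weights} with $E=\Re z$. We write $H=P-z$. The constant $\beta$ will be chosen small, depending on this family of symbols only. All estimates are uniform in $z$ and $t$.

\begin{lemma}\label{onetorus}
Let $Q=\Op(q^{E,t})$, $F=F(Q)$ and $G=G(Q)$. If $\beta$ is small enough, then for all $u\in H^2(\R^2)$,
$$
\|[H,F]u\|\le C\|GHu\|+Ch^m\|Gu\| .
$$
\end{lemma}

\begin{proof}
Since $[P,Q]$ is bounded, smooth functions of the bounded operator $Q$ preserve $H^2$. Let $Y=e^{\beta Q/h}$. By Lemma \ref{conj}, applied with $a=\cL_qp$,
$$
Y^{\mp1}HY^{\pm1}=H+R_\pm,\qquad R_\pm=\Op(r_\pm),\qquad r_\pm=\sum_{k\ge1}\frac{(\pm i\beta)^k}{k!}\cL_q^kp .
$$
The symbols $r_\pm$ are smooth in $h$, and they are $O(\beta)$ in $S(1)$ together with each of their $h$-derivatives.

The operator $\cL_q$ preserves $\cF_n$. Indeed, its principal part $H_{q_0}$ is tangent to $\cT_{E,t}$, because this manifold is Lagrangian and $q_0$ vanishes on it. Its term of order $h^j$, $j\ge1$, is a differential operator of order at most $j+1\le2j$. By (d), we get $r_\pm\in\cF_n$.

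We claim that
\be\label{division}
R_\pm=B_\pm H+Q^mC_\pm+O(h^m),
\ee
where $B_\pm$ and $C_\pm$ have symbols in $S(1)$ and $\|B_\pm\|=O(\beta)$. Let $r\in\cF_\nu$ with $\nu\ge m+2$. We can write
$$
r_0=a\,(p-E)+q_0^m\,a',
$$
where $a\in S(\langle\xi\rangle^{-2})$ and $a'\in S(1)$ depend linearly and continuously on $r_0$, and vanish on $\cT_{E,t}$ to orders $\nu-1$ and $\nu-m$. Near the tori, this is Taylor's formula in the coordinates of (c). Away from them, we divide by $(p-E)^2+q_0^{2m}$. Since $\Im z=O(h)$, the symbolic calculus gives
$$
r-a\#(p-z)-q^{\#m}\#a'\in h\,\cF_{\nu-m-2}.
$$
As $n=m(m+2)$, we can repeat this $m$ times, starting from $r_\pm$. The procedure is linear, and (\ref{division}) follows.

Now let $v=Gu$, so that $u=Yv+Y^{-1}v$ and $Fu=Yv$. Then
$$
Hu=Y(H+R_+)v+Y^{-1}(H+R_-)v .
$$
Using $GY=F$ and $GY^{-1}=1-F$, we obtain
\be\label{id1}
GHu=Hv+FR_+v+(1-F)R_-v .
\ee
We multiply (\ref{id1}) by $Y$ and subtract the result from $HFu=Y(H+R_+)v$. This gives
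\be\label{id2}
[H,F]u=G(R_+-R_-)v .
\ee

Consider the algebra of uniformly bounded operators $B$ such that $\|\ad_Q^kB\|=O(h^k)$ for $k\le m$. It contains $\Op(S(1))$ and $F$, and it contains the inverse of any of its elements when this inverse is uniformly bounded. Since $\|GQ^j\|=O(h^j)$, every $B$ in this algebra satisfies
\be\label{small}
GBQ^m=\sum_{k=0}^m(-1)^k\binom mk\,GQ^{m-k}\ad_Q^kB=O(h^m).
\ee
For $\beta$ small, the operator $L=1+FB_++(1-F)B_-$ is invertible in this algebra. By (\ref{division}) and (\ref{id1}),
$$
Hv=L^{-1}GHu-L^{-1}Q^m\big(FC_++(1-F)C_-\big)v+O(h^m)v .
$$
By (\ref{division}) and (\ref{id2}),
$$
[H,F]u=G(B_+-B_-)Hv+O(h^m)v .
$$
We insert the first formula in the second, and apply (\ref{small}) with $B=(B_+-B_-)L^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{barrier}]
Let $C_2$ be a large constant. By (\ref{density}), a greedy choice gives points $t_0<\dots<t_{j_*}$ of $\cR_*\cap[0,t_*]$ with
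$$
t_{j+1}-t_j\ge C_2h,\qquad j_*\ge c_*/h,
$$
where $c_*>0$ is independent of $h$. Put $q^j=q^{E,t_j}$, $F_j=F(\Op(q^j))$ and $G_j=G(\Op(q^j))$. The terms of $q^j$ other than the principal one are $O(h)$ in $\cA_\sigma$. So, for $C_2$ large, (b) shows that $q^j-h-q^{j+1}$ is at least $(t_{j+1}-t_j)/8$, and that its norm is $O(t_{j+1}-t_j)$. Lemma \ref{mono} and (\ref{shift}) give
\be\label{decrease}
F_{j+1}\le F(\Op(q^j)-h)\le F_j-\gamma_0G_j^2,\qquad\gamma_0:=1-e^{-2\beta}.
\ee
This holds whatever the size of the gap between $t_j$ and $t_{j+1}$.

Let $\alpha_\pm\in\cC_\pm$, and set
$$
q^\pm(X)=\pm\big(\eps-C_3(1-e^{-|X-\alpha_\pm|^2})\big).
$$
By (a), if $C_3$ is large and $h$ is small, then $q^++\eps/2\le q^j\le q^--\eps/2$ on $\R^4$ for all $j$. The norms $\|q^\pm\|_\sigma$ do not depend on $\alpha_\pm$. By Mehler's formula, $\Op(e^{-|X-\alpha|^2})\phi_\alpha=(1+h)^{-2}\phi_\alpha$. So $\phi_{\alpha_\pm}$ is an eigenvector of $\Op(q^\pm)$ with eigenvalue $\pm\eps+O(h)$. For $\beta$ small, Lemma \ref{mono} yields
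\be\label{ends}
\langle F_j\phi_{\alpha_-},\phi_{\alpha_-}\rangle\le Ce^{-2\beta\eps/h},\qquad\langle F_ju,u\rangle\ge\tfrac12|\langle u,\phi_{\alpha_+}\rangle|^2\quad(u\in L^2).
\ee

We now fix $\beta$. Let $f=\phi_{\alpha_-}$, $u=H^{-1}f$ and $A_j=\langle F_ju,u\rangle$. We have $F_ju=H^{-1}(F_jf+[H,F_j]u)$ and $\|H^{-1}\|\le h^{-N}$. Since $F_j^2\le F_j$ and $G_j^2\le F_j$, Lemma \ref{onetorus} and (\ref{ends}) give
$$
\|F_ju\|\le Ch^{-N}e^{-\beta\eps/h}+Ch\|G_ju\| .
$$
As $F_j=F_j^2+G_j^2$, it follows that, for $h$ small,
$$
A_j\le2\|G_ju\|^2+Ch^{-2N}e^{-2\beta\eps/h}.
$$
Combining this with (\ref{decrease}), we get
$$
A_{j+1}\le(1-\gamma_0/2)A_j+Ch^{-2N}e^{-2\beta\eps/h}.
$$
Since $A_0\le h^{-2N}$ and $j_*\ge c_*/h$, the quantity $A_{j_*}$ is exponentially small. By (\ref{ends}), there is $c>0$ such that
\be\label{kernel}
|\langle(P-z)^{-1}\phi_{\alpha_-},\phi_{\alpha_+}\rangle|\le e^{-c/h},\qquad\alpha_\pm\in\cC_\pm .
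\ee

Up to the factor $(2\pi h)^{-2}$, this bounds the kernel of the operator in (\ref{mainest}). Its Hilbert--Schmidt norm over $\{|\alpha_-|\le e^{c/4h}\}$ is thus exponentially small. For the remaining part, let $u'=(P-\bar z)^{-1}\phi_{\alpha_+}$. Commuting $x$ with the resolvent gives $\|xu'\|+\|hDu'\|=O(h^{-2N})$. Hence $\||\alpha|Tu'\|=O(h^{-2N})$, and the $L^2$ norm of $Tu'$ over $\{|\alpha|>e^{c/4h}\}$ is exponentially small too.
\end{proof}

\section{Exponentially accurate quasimodes}\label{secquasi}

We consider a chart satisfying (T), and we use the notations of (Q2).

\begin{lemma}\label{separation}
Let $D'\subset D$ be compact. There is an $M$-exceptional set $\cH$ such that $|\mu_k-\mu_l|\ge h^{M+5}$ whenever $h\notin\cH$ is small, $k\ne l$, and $I_k,I_l\in D'$.
\end{lemma}

\begin{proof}
The pair $(\mu_k,h\partial_h\mu_k)$ is the value at $I_k$ of a map that is $O(h)$-close in $C^1$ to $(K,I\cdot\omega)$. By (K1) and (T), the latter map is an embedding of $D$. So $f=\mu_k-\mu_l$ satisfies $|f|+h|f'|\ge2ch$ when $I_k,I_l\in D'$. Also $f''=O(h^{-2})$.

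Divide $[h_1/2,h_1]$ into $O(h_1^{-1})$ intervals of length at most $c'h_1^2$, with $c'$ small. Suppose that one of them contains a point at which $I_k,I_l\in D'$ and $|f|<h^{M+5}$. Then $|f'|\ge c/2$ on the whole interval, so such points occupy a length $O(h_1^{M+5})$ in it. Summing over the intervals and over the $O(h_1^{-4})$ pairs $(k,l)$ gives $O(h_1^M)$. We conclude by summing over dyadic values of $h_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi}]
Fix small numbers $\eps,\eta'>0$. By the theorems of Lebesgue and Vitali, there are finitely many disjoint, arbitrarily short, closed intervals $\cJ_i$ that cover $\cR$ up to measure $\eta'$, and in each of which $\cR$ has density greater than $1-\eta'$. Let $\cJ'_i$ be the closed concentric interval of length $(1-4\eta')|\cJ_i|$. Each of the two components of $\cJ_i^\circ\setminus\cJ'_i$ contains a density point of $\cR$; call these points $a_i<b_i$. Set
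$$
\cB_i=\kappa\big(\T^2\times\{E_1-3\eps<K<E_2+3\eps,\ s\in\cJ_i^\circ\}\big).
$$
If $\eps$ is small and the $\cJ_i$ are short enough, then $\cB_i\subset\cV$, and $p\circ\kappa-K$ has $C^1$ norm less than $\eps$ there, in the coordinates $(\theta,K,s)$.

For $E_0\in[E_1-\eps,E_2+\eps]$, the set $p^{-1}(E_0)\cap\cB_i\cap\{a_i\le s\le b_i\}$ is a KAM domain. Let $\cC_-=\R^4\setminus\cB_i$. Let $\cC_+\subset\cB_i\cap\{a_i<s<b_i\}$ be a compact neighborhood of $\{E_1\le K\le E_2,\ s\in\cJ'_i\}$. Put $a=h^{M+7}$. By Theorem \ref{barrier} and compactness in $E_0$, there is $c>0$ such that
\be\label{lines}
\|\one_{\cC_-}T(P-z)^{-1}T^*\one_{\cC_+}\|\le e^{-c/h}\quad\mbox{for }\Re z\in[E_1-\eps,E_2+\eps],\ |\Im z|=a .
\ee

Let $h$ be outside the set $\cH$ of Lemma \ref{separation}. Consider the indices $k$ for which $I_k$ is within $2h$ of $\{E_1\le K\le E_2,\ s\in\cR\cap\cJ'_i\}$, and set
$$
v_k=e^{-(P-\mu_k)^2/a^2}\,T^*\one_{\cC_+}Tw_k,\qquad E_k=\frac{\langle Pv_k,v_k\rangle}{\|v_k\|^2},\qquad r_k=(P-E_k)v_k .
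$$
By (Q2), $v_k=w_k+O(h^\infty)$ and $E_k=\mu_k+O(h^\infty)$. By construction, $r_k\perp v_k$. We write the functions of $P$ occurring in $v_k$ and $r_k$ as Cauchy integrals over the lines $\Im z=\pm a$. On these lines the Gaussian has modulus $e^{1-(\Re z-\mu_k)^2/a^2}$. Hence (\ref{lines}) gives
\be\label{confined}
\|Tv_k\|_{L^2(\R^4\setminus\cB_i)}+\|Tr_k\|_{L^2(\R^4\setminus\cB_i)}=O(e^{-c/h}).
\ee
Call $k$ {\it good} if $\|r_k\|\le e^{-c/2h}$, and {\it bad} otherwise. For good $k$, the functions $u_k=v_k/\|v_k\|$ satisfy (\ref{expquasi}) with a smaller $c$. They are almost orthogonal by (Q2), and the $E_k$ are separated by Lemma \ref{separation}. It remains to count them.

Each bad index provides an additional state $r_k/\|r_k\|$. By (\ref{confined}), its FBI transform is concentrated in $\cB_i$. Because of the Gaussian factor, both $v_k$ and this state have spectral measure concentrated in $[\mu_k-a/h,\mu_k+a/h]$, up to $O(h^\infty)$. These intervals are disjoint. Therefore the $v_k$, together with the additional states, are orthonormal modulo $O(h^\infty)$.

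Let $n_i$ be the number of indices with $\mu_k\in\Delta$, and $n'_i$ the number of bad ones among them. On bounded sets of phase space, $TP=pT+O(h^{1/2})$. So, for any fixed neighborhood $\Delta'$ of $\overline\Delta$, each of the corresponding $n_i+n'_i$ states has mass $1-o(1)$ in $\cB_i\cap p^{-1}(\Delta')$. For any set $\cB$, the operator $T^*\one_{\cB}T$ has trace $(2\pi h)^{-2}\vol\cB$. Letting $\Delta'$ decrease to $\overline\Delta$, we find
$$
(2\pi h)^2(n_i+n'_i)\le\vol(\cB_i\cap p^{-1}(\Delta))+o(1).
$$
On the other hand, the squares of side $h$ centered at the $I_k$ tile the plane. Hence
$$
(2\pi h)^2n_i\ge\vol(\Lambda\cap p^{-1}(\Delta)\cap\{s\in\cJ'_i\})-o(1).
$$
After summation over $i$, both volumes equal $\vol(\Lambda\cap p^{-1}(\Delta))+O(\eta'|\Delta|)$. Indeed, $p\circ\kappa=K$ for $s\in\cR$, and $\partial_K(p\circ\kappa)\ge1/2$ on the $\cB_i$. The number of good indices is $\sum_i\big(2n_i-(n_i+n'_i)\big)$, and $\vol(\Lambda\cap p^{-1}(\Delta))$ is comparable to $|\Delta|$. This gives (\ref{count}) when $\eta'$ is small.
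\end{proof}

Suppose that $\cV$ is bounded, and that $W\subset\R^2$ is at positive distance from its projection. The Gaussian decay of $\phi_\alpha$ shows that $\one_WT^*\one_\cV$ is exponentially small. So (\ref{expquasi}) and interior elliptic estimates give, for some $c'>0$,
\be\label{position}
\|u_k\|_{H^1(W)}\le e^{-c'/h}.
\ee

\begin{proof}[Proof of Corollary \ref{cor}]
We apply Theorem \ref{quasi} with $\eta/2$, with $\cV$ small, and with $\Delta$ slightly smaller than $[E_1,E_2]$. By (\ref{position}), the $u_k$ can be cut off to a fixed compact set. Then (i) follows from (R0) with $N=M+7$. In (ii), the functions $u_k$ and $\overline{u_k}$ are almost orthogonal quasimodes with the same $E_k$. Hence $P$ has two eigenvalues, counted with multiplicity, within $O(e^{-c/h})$ of $E_k$.
\end{proof}

\section{Completion of the proof}

We now prove Theorem \ref{shape}. We first produce the tori.

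\begin{lemma}\label{bottom}
For every $\eta'>0$ there is $\eps_0>0$, locally uniform in $V$, with the following property. If $0<E_0<\eps_0$ and $|\Gamma|\le\eps_0|\partial U|$, there are one or two KAM charts, with disjoint images and satisfying {\rm(T)}, whose KAM tori of energy $E_0$ avoid $\Gamma\times\{0\}$ and carry a proportion at least $1-\eta'$ of the Liouville measure of $\{p=E_0,\ x\in U\}$.
\end{lemma}

\begin{proof}
In analytic Birkhoff coordinates, $p=\lambda\cdot I+\frac12AI\cdot I+O(|X|^5)$. Put $I=E_0J$, and let $J$ vary near the segment $\{\lambda\cdot J=1,\ J_1,J_2\ge0\}$, from which we remove fixed small neighborhoods of the two ends. In a fixed complex neighborhood,
$$
E_0^{-2}p=E_0^{-1}\lambda\cdot J+\tfrac12AJ\cdot J+O(E_0^{1/2}).
$$
We apply the KAM theorem with $\tau=2$, a small fixed Diophantine constant $\gamma$, and $E_0\to0$. In the rescaled variables, $\kappa$ and $K$ differ from their unperturbed values by $o(1)$ in $C^2$.

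Along the curve $K=E_0$, the derivatives of $s$ and of $I\cdot\omega$ are non-zero multiples of $K''\omega^\perp\cdot\omega^\perp$ and $K''I\cdot\omega^\perp$. After rescaling, these quantities tend to $A\lambda^\perp\cdot\lambda^\perp$ and $AJ\cdot\lambda^\perp$. The first one is non-zero, which gives (K1). The second one is affine and non-constant on the segment, so it has at most one zero. Removing a small neighborhood of this zero leaves one or two charts that satisfy (T).

The variable $s$ ranges over an interval of length comparable to $E_0$, and the rescaled frequency $\omega_2$ is comparable to $1/E_0$. The frequency is therefore Diophantine as soon as $|sk_1+k_2|\ge C\gamma E_0|k|^{-2}$ for all $k\ne0$. The values of $s$ that violate this condition have relative measure $O(\gamma)$. Discarding also a null set and small neighborhoods of the ends, we obtain the compact sets $\cR$.

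Finally, $s/E_0$ is a uniformly Lipschitz function of $X/\sqrt{E_0}$ on compact parts of the charts, and $|\partial U|$ is comparable to $\sqrt{E_0}$. So the values of $s$ taken there on $\Gamma\times\{0\}$ form a compact set of relative measure $O(|\Gamma|/|\partial U|)$. We remove a small neighborhood of it from $\cR$. The relative Liouville measure of each discarded part can be made as small as we wish.
\end{proof}

The next lemma is a quantitative form of the necessity of [ND], which is pointed out in \cite{DaMa}.

\begin{lemma}\label{width}
Let $W$ be a neighborhood of $\Gamma$, and let $c_1>0$. There are $c,\delta>0$ with the following property. If $\rho\in{\rm Res}_\delta$ has a resonant state with $\|u\|_{L^2(\ddot O)}=1$ and $\|u\|_{L^2(W)}\le e^{-c_1/h}$, then {\rm(\ref{narrow})} holds for $h$ small.
\end{lemma}

\begin{proof}
Shrinking $W$ and $c_1$, we may assume that $W$ is open and that $\|u\|_{H^1(W)}\le e^{-c_1/h}$. Let $\chi_0\in C_0^\infty(\ddot O)$ be equal to $1$ near $U$. We take its support so close to $U$ that $Z\cap\supp\chi_0\subset W$, and that $d_V(\cdot,\cM)\ge S_0-c_1/2$ and $d_V(U,\cdot)\le S_0$ on it. On the compact set $\supp\nabla\chi_0\setminus W$, we then have $d_V(U,\cdot)+d_V(\cdot,\cM)\ge S_0+c_2$ with $c_2>0$. We use the hypothesis on $W$, and (R2) outside $W$. This gives $c_3>0$ such that, for $\delta$ small,
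\be\label{source}
\|e^{-d_V(\cdot,\cM)/h}[P,\chi_0]u\|=O(e^{-(S_0+c_3)/h}).
\ee

Take $V_1$ as in (R3), supported where $\chi_0=1$. Since $u$ is outgoing,
$$
(1-\chi_0)u=-R_1(\rho)[P,\chi_0]u .
$$
Let $B$ be a large ball. For $f\in L^2(B\cap\cM)$, the function $w=R_1(\rho)f$ is $O(h^{-C}\|f\|)$ in $H^1_{\rm loc}$, and solves $(P+V_1-\rho)w=0$ in $\ddot O$. In $\ddot O$, the function $V+V_1-E_0$ is positive and at least $(V-E_0)_+$. We apply Agmon's inequality with the weight $(1-\eps)(d_V(\cdot,\cM)-\eps)_+$. For $\eps$ small, and then $\delta$ small, it gives
$$
\|e^{d_V(\cdot,\cM)/h}w\|_{L^2(\ddot O)}=O(e^{c_3/2h})\|f\| .
$$
The kernel of $R_1(\rho)$ is symmetric, so $\int uf=-\int w\,[P,\chi_0]u$. With (\ref{source}), we obtain
$$
\|u\|_{L^2(B\cap\cM)}=O(e^{-(S_0+c_3/2)/h}).
$$
Finally, let $\chi_1\in C_0^\infty(B)$ be non-negative and equal to $1$ near the closure of $\ddot O$. Green's formula gives
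$$
\Im\rho\int\chi_1|u|^2=h^2\,\Im\int\bar u\,\nabla\chi_1\cdot\nabla u .
$$
By interior elliptic estimates, the right-hand side is $O(\|u\|^2_{L^2(B\cap\cM)})$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
We take the charts of Lemma \ref{bottom} with $\eta'=\eta/8$. A point of energy $E_0$ above $\partial U$ has $\xi=0$. Hence the projections of the KAM tori of energy $E_0$ avoid $\Gamma$.

Fix $\chi\in C_0^\infty(\ddot O)$, equal to $1$ near $U$ and supported where $\widetilde V=V$. We apply Theorem \ref{quasi} in each chart, with $\eta'$ in place of $\eta$ and with a small interval $[E_1,E_2]$ centered at $E_0$. We choose the neighborhoods $\cV$ small and disjoint, and we let $\cH$ be the union of the exceptional sets. By (\ref{position}), there are a neighborhood $W$ of $\Gamma$, on which $\chi=1$, and a constant $c_1>0$, such that
\be\label{quasiwell}
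\|(\widetilde P-E_k)\chi u_k\|+\|u_k\|_{L^2(W)}\le e^{-2c_1/h}.
\ee
The $\chi u_k$ coming from the two charts are orthonormal modulo $O(h^\infty)$. Decreasing $c_1$, we see from (R1) and (R2) that, for all small $\delta$, every normalized resonant state $u$ with $\rho\in{\rm Res}_\delta$ satisfies
\be\label{resonantwell}
\|(\widetilde P-\Re\rho)\chi u\|\le e^{-2c_1/h}.
\ee
Neither $W$ nor $c_1$ depends on $\delta$.

Let $N=M+9$, and call {\it clusters} the connected components of $\sigma(\widetilde P)+[-h^N,h^N]$ near $E_0$. There are $O(h^{-2})$ eigenvalues, so each cluster has length $O(h^{M+7})$. It thus contains at most one $E_k$ from each chart. For a given cluster, let $\Pi$ be its spectral projector, $r$ the rank of $\Pi$, and $r'\le2$ the number of $E_k$ that it contains.

By (\ref{quasiwell}), every $E_k$ close to $E_0$ belongs to a cluster, and then
$$
\Pi\chi u_k=\chi u_k+O(h^{-N}e^{-2c_1/h}).
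$$
Hence $r\ge r'$. If $r=r'$, the $\Pi\chi u_k$ form an almost orthonormal basis of the range of $\Pi$, and therefore $\|\one_W\Pi\|=O(h^{-N}e^{-2c_1/h})$. By (R1), such a cluster carries $r$ resonances. By (\ref{resonantwell}), their states satisfy $\chi u=\Pi\chi u+O(h^{-N}e^{-2c_1/h})$, so that $\|u\|_{L^2(W)}\le e^{-c_1/h}$. Lemma \ref{width} then gives (\ref{narrow}) for these resonances, with $c$ independent of $\delta$ when $\delta$ is small.

It remains to count the other clusters. For them $r>r'$ and $r'\le2$, so $r\le3(r-r')$. Let $\Delta=[E_0-\delta,E_0+\delta]$ and $v_\delta=\vol\{\xi^2+\widetilde V\in\Delta\}$. By Weyl's law, the clusters contained in $\Delta$ satisfy
$$
\sum r=(2\pi h)^{-2}(v_\delta+o(1)),
$$
and the clusters that meet the ends of $\Delta$ contribute only $o(h^{-2})$. By (\ref{count}) and Lemma \ref{bottom}, for $\delta$ small,
$$
\sum r'\ge(2\pi h)^{-2}\big((1-2\eta')v_\delta-o(1)\big).
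$$
The clusters with $r>r'$ therefore carry a proportion at most $6\eta'+o(1)<\eta$ of ${\rm Res}_\delta$. This proves Theorem \ref{shape}.
\end{proof}

\end{document}
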